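\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\df}{{\,\stackrel{\mathrm{def}}{=}\,}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sing}{\mathcal{S}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Rel}{\mathrm{Rel}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\dev}{\mathrm{dev}}
\newcommand{\sys}{\mathrm{sys}}
\newcommand{\Mod}{\mathrm{Mod}}
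\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Bx}{\mathrm{Box}}
\newcommand{\supp}{\operatorname{supp}}

\title[Horocycle dynamics in rank one]{Horocycle dynamics in rank one invariant subvarieties: complete measure classification and equidistribution of all orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\M$ be a rank-one invariant subvariety of a stratum of translation surfaces, of any Rel-dimension. We classify all ergodic horocycle invariant probability measures on $\M$, including those carried by surfaces with horizontal saddle connections, and we prove that every horocycle orbit in $\M$ is equidistributed in its closure. In particular $\M$ satisfies the weak classification of Chaika, Weiss and Ygouf, and every surface in $\M$ has exact quadratic asymptotics for saddle connections. We also show that the weak classification can fail in rank two.
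\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The group $G \df \SL_2(\R)$ acts on every stratum $\H$ of area-one translation surfaces. Set
\[
u_s \df \begin{pmatrix} 1&s\\0&1\end{pmatrix},\qquad
u^-_s \df \begin{pmatrix} 1&0\\s&1\end{pmatrix},\qquad
g_t \df \begin{pmatrix} e^t&0\\0&e^{-t}\end{pmatrix},
\]
and let $U=\{u_s\}$, $A=\{g_t\}$, $B=AU$. The action of $U$ is the {\em horocycle flow}. On a homogeneous space, Ratner's theorems \cite{R1,R2} say that the ergodic measures of a unipotent flow are homogeneous and that each orbit is equidistributed in its closure. In strata this picture breaks down already in genus two: there are orbits in $\H(1,1)$ \cite{CSW} and in $\H(2)$ \cite{CKS} which are not generic for any measure. Both of these strata have rank two. We prove that in every invariant subvariety of rank one, both of Ratner's theorems have complete analogues.

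Our starting point is the work of Chaika, Weiss and Ygouf \cite{CWY}. In their terminology, an invariant subvariety $\M$ satisfies the {\em weak classification of $U$-invariant measures} if every ergodic $U$-invariant probability measure on $\M$, for which almost no surface has a horizontal saddle connection, is the image under real Rel of the affine measure $m_\N$ of an invariant subvariety $\N\subset \M$. They proved this when $\M$ has rank one and Rel-dimension one, and for spaces obtained from these by marking points. They left open the case of higher Rel-dimension.

We now describe our results. The definitions are in \S\ref{sec: strata} and the formal statements are in the body of the paper. Let $\M$ be any rank-one invariant subvariety. Theorem \ref{thm: weak} shows that $\M$ satisfies the weak classification. Our main result, Theorem \ref{thm: main}, also removes the restriction on horizontal saddle connections. It states that {\em every} $q\in\M$ is generic for an ergodic measure $\mu_q$ whose support is $\overline{Uq}$, and that there are just two possibilities. Either $q$ is horizontally periodic and $\mu_q$ is the Haar measure on a torus of twists. Or $\mu_q$ comes from the affine measure on a rank-one locus of possibly disconnected surfaces, by applying real Rel and then opening the singularities into a fixed graph of horizontal saddle connections. This classifies all ergodic measures and all orbit closures in $\M$. The conditional results of \cite{CWY} on large circles and on counting become unconditional (Corollary \ref{cor: counting}). New examples include the Prym eigenform loci \cite{Mc} in $\H(1,1,1,1)$. The hypothesis on the rank cannot be relaxed to `rank at most two': for equidistribution this is shown by \cite{CSW,CKS}, and for the weak classification by Proposition \ref{prop: rank two}. We obtain no classification in higher rank.

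The obstacle in higher Rel-dimension is identified in \cite[Remark 3.4]{CWY}. Suppose that a measure is invariant under a subspace $W$ of real Rel. Two nearby horocycles may drift very far apart along $W$ before they separate in a new direction. To cancel the drift along $W$ one needs the identity $\Rel_{v'}\circ\Rel_v=\Rel_{v+v'}$ for large vectors, and this is false in general. It does hold when some element of $G$ makes both vectors short compared to the systole. We use a counting argument to find pairs of points for which this is the case. The count works because invariance under $U\times W$ forces the measure to have transverse dimension at least $2+\dim W$, whereas the pairs we must avoid account only for dimension $\dim W$. The argument applies to any measure carried by one leaf of the foliation spanned by $G$ and Rel, even on disconnected surfaces (Theorem \ref{thm: leaf}). This generality is what allows us to collapse horizontal saddle connections.

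Horocycle invariant measures on spaces of branched covers of Veech surfaces were studied in \cite{EMS,EMaMo}. For eigenform loci in genus two, the classification was begun by Calta and Wortman \cite{CW} and completed by Bainbridge, Smillie and Weiss \cite{BSW}, who also proved that all orbits there equidistribute. Their list of measures is the model for Theorem \ref{thm: main}. Pushing measures by real Rel is an idea of Calta \cite{Ca}. Measures invariant under all of real Rel are treated in \cite{SSWY}. A sequel to \cite{CWY} on orbit closures in rank one, without a classification of measures, is announced in that paper; we have not seen it. Solan \cite{So} has announced a proof of Forni's conjecture on the limits of $g_{t*}\mu$ as $t\to\pm\infty$, in all strata, with an outline that relies on work in preparation. Combined with the estimates of \cite{CWY}, his statement would give the weak classification in rank one, and his outline also plays a covering estimate against invariance in unstable directions. It does not describe the measures with horizontal saddle connections, or individual orbits, and we do not use it. Our drift and counting arguments descend from those of Ratner \cite{R1} and of Margulis and Tomanov \cite{MT}. Section \ref{sec: passage} is a variant of the linearization technique of Dani and Margulis \cite{DM}, as adapted to strata in \cite{BSW,CWY}.

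\section{Strata of connected and disconnected surfaces}\label{sec: strata}
We refer to \cite{BSW,CWY,FM} for background. Invariant measures are always Borel probability measures. A point $q$ is {\em generic} for $\mu$ if its {\em orbit averages} $\frac1T\int_0^T\delta_{u_sq}\,ds$ converge weak-$*$ to $\mu$ as $T\to\infty$.

\subsection{Invariant subvarieties}
Let $\H$ be a stratum of connected area-one translation surfaces, with underlying surface $S$ and a nonempty set $\Sigma$ of labeled singularities. Marked points are allowed and count as singularities. Let $\H_{\mathrm m}$ be the space of marked surfaces, and let $\dev:\H_{\mathrm m}\to H^1(S,\Sigma;\R^2)$ be the period map. We write cohomology classes as $\xi+\bi\eta$ with $\xi,\eta$ real, and set $V_\C\df V\oplus\bi V$ for a real subspace $V$. Let $\Res$ be the restriction map to absolute cohomology, and let $Z\subset H^1(S,\Sigma;\R)$ be its kernel on real classes. The pure mapping class group $\Mod(S,\Sigma)$ acts trivially on $Z$.

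An {\em invariant subvariety} is a $G$-orbit closure $\M\subset\H$. We use the following results of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}; see \cite{SSWY,SY} for this formulation. The preimage of $\M$ in $\H_{\mathrm m}$ is a locally finite union of closed submanifolds, permuted transitively by $\Mod(S,\Sigma)$, each of which is modeled via $\dev$ on the area-one part of $V_\C$ for some real subspace $V$. Each $\M$ is the support of an affine measure $m_\M$, and these are exactly the ergodic $G$-invariant measures.

We put $Z_\M\df V\cap Z$. The {\em Rel-dimension} of $\M$ is $\dim Z_\M$, and the {\em rank} \cite{Wr} is $\frac12\dim\Res(V)$. Suppose $\M$ has rank one and $q_n\to q$ in its preimage in $\H_{\mathrm m}$. For large $n$, the points $q_n$ and $q$ lie on a common submanifold of the union. Their absolute periods then give two bases of the plane $\Res(V)$ with the same area, so
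\begin{equation}\label{eq: rank one}
\Res\,\dev(q_n)=h_n\,\Res\,\dev(q),\qquad\text{with } h_n\in G,\ \ h_n\to\Id .
\end{equation}

\subsection{Framed surfaces and Rel}
A {\em framing} of a translation surface is a choice of one rightward horizontal prong at each singularity. From now on $\Y$ denotes a space of framed, possibly disconnected, surfaces: a finite product of strata of framed surfaces, with a prescribed area for each component and total area one. Every component has at least one singularity. A framed surface has no nontrivial automorphisms, so $\Y$ is a manifold. We use the notation $S,\Sigma,\dev,Z,\Y_{\mathrm m}$ as before. The diagonal action of $G$ lifts to an action of its universal cover $\widetilde G$ on $\Y$. We regard $B$, the group $\{u_s^-\}$ and a neighborhood of the identity in $G$ as subsets of $\widetilde G$.

Let $\sys(q)$ be the length of the shortest saddle connection of $q$. The sets
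\[
\K_\rho\df\{q\in\Y:\sys(q)\ge\rho\},\qquad \rho>0,
\]
are compact and exhaust $\Y$. For a set $X$ of surfaces, $X_\infty$ is the set of those without horizontal saddle connections. A measure is {\em saddle connection free} if it is carried by such surfaces.

Each $v\in Z_\C$ defines a vector field on $\Y$ which is constant in period coordinates. Its time-one map is $\Rel_v$. The map $(q,v)\mapsto\Rel_v(q)$ is defined and smooth on an open set, and
\begin{equation}\label{eq: equivariance}
h\,\Rel_v(q)=\Rel_{hv}(hq)\qquad (h\in\widetilde G),
\end{equation}
where either side is defined if the other is. Fix a Euclidean norm on $Z$ such that $|z(\sigma)|\le\|z\|$ for every path $\sigma$ with endpoints in $\Sigma$, and set $\|x+\bi y\|^2=\|x\|^2+\|y\|^2$.

\begin{lem}\label{lem: law}
Let $q\in\Y$ and $v,v'\in Z_\C$.
\begin{itemize}
\item[(a)] If $\Rel_v(q)$ is defined then $|\sys(\Rel_v(q))-\sys(q)|\le\|v\|$. It is defined whenever $\|v\|<\sys(q)$.
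\item[(b)] If $\|hv\|+\|hv'\|<\sys(hq)$ for some $h\in\widetilde G$, then $\Rel_{v'}(\Rel_v(q))$ and $\Rel_{v+v'}(q)$ are defined and equal.
\end{itemize}
\end{lem}

\begin{proof}
Locally, $\sys$ is the minimum of the lengths of finitely many saddle connections, and each length changes at speed at most $\|v\|$ along the vector field $v$. This gives the inequality. If $\|v\|<\sys(q)$, the trajectory therefore stays in a compact set up to time one. For (b), we may assume $h=\Id$ by \eqref{eq: equivariance}. By (a), $\Rel_{t'v'}(\Rel_{tv}(q))$ is defined for all $(t,t')\in[0,1]^2$. Its periods are $\dev(q)+tv+t'v'$, so the diagonal $t=t'$ is a trajectory of $v+v'$.
\end{proof}

\subsection{Nondivergence and real Rel}
The following is \cite[Thm.~6.3]{MW1}, applied to each component.

\begin{thm}[Minsky--Weiss]\label{thm: MW}
There are $C,\alpha,\rho_0>0$, depending only on $\Y$, with the following property. If $I$ is a compact interval and each saddle connection of $q$ has length at least $\rho_0$ on $u_sq$ for some $s\in I$, then $|\{s\in I:u_sq\notin\K_\rho\}|\le C\rho^\alpha|I|$ for all $\rho>0$.
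\end{thm}

\begin{cor}\label{cor: nondiv}
For every $\varepsilon>0$ there is $\rho>0$ such that:
\begin{itemize}
\item[(I)] For every compact $K\subset\Y_\infty$ there are a neighborhood $\mathcal W$ of $K$ and $T_0>0$ such that $|\{s\in I:u_sq\notin\K_\rho\}|\le\varepsilon|I|$ for all $q\in\mathcal W$ and all intervals $I\ni0$ with $|I|\ge T_0$.
\item[(II)] Every saddle connection free $U$-invariant measure gives mass at least $1-\varepsilon$ to $\K_\rho$.
\end{itemize}
Moreover, if $q\in\Y_\infty$ then every weak-$*$ limit $\nu$ of its orbit averages is a saddle connection free $U$-invariant probability measure.
\end{cor}

\begin{proof}
On surfaces near $K$, the saddle connections shorter than $\rho_0$ have vertical component bounded away from zero. Otherwise they would accumulate on a chain of horizontal saddle connections of a surface in $K$. So (I) follows from Theorem \ref{thm: MW}, and (II) follows from (I) by integration. Applying (I) to $g_{-t}q$ gives $\nu(g_t\K_\rho)\ge1-\varepsilon$ for all $t$, so $\nu$ has mass one. A surface with a horizontal saddle connection lies outside $g_t\K_\rho$ for all large $t$. Hence $\nu(\Y\sm\Y_\infty)\le\varepsilon$ by Fatou's lemma.
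\end{proof}

If $q\in\Y_\infty$ then, by (I), for each $t$ there is $s$ with $g_{-t}u_sq\in\K_\rho$. Since $g_{-t}u_sz=e^{-t}z$ for $z\in Z$, Lemma \ref{lem: law} recovers the known fact \cite{MW2} that the {\em real Rel} maps $\Rel_z$, $z\in Z$, define an action of $Z$ on $\Y_\infty$. Thus $B\ltimes Z$ acts continuously on $\Y_\infty$, and $Z$ commutes with $U$.

\begin{remark}\label{rem: generic}
Let $q\in\Y_\infty$ be generic for a saddle connection free measure $\mu$. By the portmanteau theorem, its orbit averages also converge against bounded continuous functions on $\Y_\infty$. Hence, if $\Psi$ is an element of $B\ltimes Z$, or a continuous $U$-equivariant map from $\Y_\infty$ to a stratum, then $\Psi(q)$ is generic for $\Psi_*\mu$.
\end{remark}

\subsection{Rank-one loci}
The group $L\df G\ltimes Z_\C$ acts on $H^1(S,\Sigma;\R^2)$ by $(h,v)\omega=h\omega+v$. Through period coordinates it acts locally on $\Y$, by $(h,v)\cdot q\df\Rel_v(hq)$. For $q$ in a compact set and for elements in a small enough neighborhood $\mathcal O$ of the identity, this satisfies the group law, and $\ell\mapsto\ell\cdot q$ embeds $\mathcal O$ in $\Y$. We call a set $\mathcal O\cdot q$, with $\mathcal O$ small and compact, a {\em plaque}.

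For a subspace $W\subset Z$, the local orbits of $L_W\df G\ltimes W_\C$ define a foliation $\F_W$ of $\Y$, with leaves of dimension $3+2\dim W$. We write $\F\df\F_Z$. The group $L_W$ is unimodular, and its Haar measure induces a volume on each leaf of $\F_W$.

\begin{defin}
A {\em rank-one locus} in $\Y$ is a leaf $\N$ of finite volume of some $\F_W$. We write $Z_\N\df W$, and $m_\N$ for the normalized volume.
\end{defin}

The local leaves in a small foliated chart have volume bounded below, so only finitely many of them belong to $\N$. Hence $\N$ is a closed embedded submanifold. The measure $m_\N$ is $\widetilde G$-invariant, so it is saddle connection free by Poincar\'e recurrence for $g_{-t}$. It is also invariant under $Z_\N$.

\begin{lem}\label{lem: countable}
Each leaf of $\F$ contains at most countably many rank-one loci.
\end{lem}

\begin{proof}
Fix a lift $\mathcal L\subset\Y_{\mathrm m}$ of the leaf. Writing $\dev=\xi+\bi\eta$, the space $V=\R\xi+\R\eta+Z$ is constant along $\mathcal L$. Let $\widetilde\N\subset\mathcal L$ be a lift of a rank-one locus $\N$, with stabilizer $\Gamma\subset\Mod(S,\Sigma)$. The space $V_\N=\R\xi+\R\eta+Z_\N$ is constant along $\widetilde\N$ and is $\Gamma$-invariant. Since $\Gamma$ acts trivially on $Z$,
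\[
V'\df\sum_{\gamma\in\Gamma}(\gamma-1)V=\sum_{\gamma\in\Gamma}(\gamma-1)V_\N\subset V_\N .
\]
Let $\lambda$ be a linear functional on $V_\N$ that vanishes on $V'$. Then $(\lambda(\xi),\lambda(\eta))$ defines a $\widetilde G$-equivariant map $\N\to\R^2$. The only $G$-invariant probability measure on $\R^2$ is the Dirac mass at $0$, so this map vanishes and $\lambda=0$. Thus $V_\N=V'$. In particular $V_\N$ is determined by $V$ and finitely many mapping classes, so there are countably many possibilities for it. Finally, $\widetilde\N$ is a connected component of the submanifold $\mathcal L\cap\dev^{-1}((V_\N)_\C)$ of $\mathcal L$, and there are countably many components.
\end{proof}

\begin{defin}\label{def: rank one set}
A set $X\subset\Y_\infty$ is {\em of rank one} if it is $U$-invariant and closed in $\Y_\infty$, and whenever $q_n\to q$ in $X$ we have $q_n=\ell_n\cdot q$ for large $n$, with $\ell_n\to\Id$ in $L$.
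\end{defin}

Such a set is locally contained in a plaque, so it meets only countably many leaves of $\F$. One example is $\N_\infty$, for a rank-one locus $\N$. By \eqref{eq: rank one}, another is the set of all framings of surfaces in $\M_\infty$, for a rank-one invariant subvariety $\M$.

\section{Horocycle invariant measures carried by a leaf}\label{sec: leaf}
{\em In this section $\mu$ is an ergodic saddle connection free $U$-invariant measure on $\Y$ which gives positive, and hence full, mass to a leaf of $\F$.} In particular some plaque has positive measure.

The stabilizer of $\mu$ in $B\ltimes Z$ is closed. Let $W$ be the identity component of its intersection with $Z$, let $k\df\dim W$, and decompose $y\in Z$ as $y^W+y^\perp\in W\oplus W^\perp$. Let $\mathfrak s\subset\R\times W^\perp$ be the Lie algebra of the stabilizer of $\mu$ in $A\ltimes W^\perp$, where $(1,0)$ generates $g_t$. By the definition of $W$,
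\begin{equation}\label{eq: maximal}
\mathfrak s\cap(\{0\}\times W^\perp)=\{0\}.
\end{equation}

If $q'=(h,v)\cdot q$ with $(h,v)$ near the identity, we call $(h,v)$ the {\em displacement} of the pair $q,q'$, and we write
\[
h=\begin{pmatrix}a&b\\c&d\end{pmatrix},\qquad v=x+\bi y,\qquad \kappa\df\max(|c|,\|y^\perp\|).
\]
On a plaque $P=\mathcal O\cdot q_0$ we use the following functions. For $q=(M,w_1+\bi w_2)\cdot q_0$, put
\[
\gamma(q)\df M_{21}/M_{22}\in\R,\qquad\zeta(q)\df w_2/M_{22}\in Z .
\]
Multiplying out in $L$ shows that
\begin{equation}\label{eq: decomposition}
q=\ell\cdot\big((u^-_{\gamma(q)},\bi\zeta(q))\cdot q_0\big)\quad\text{for some small }\ell\in B\ltimes Z,
\end{equation}
and that the displacement of $q,q'\in P$ satisfies, with primes referring to $q'$,
\begin{equation}\label{eq: displacement}
c=M_{22}M'_{22}(\gamma'-\gamma),\qquad y=M_{22}'(\zeta'-\zeta)+c\,(M_{12}\zeta-w_1).
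\end{equation}

\subsection{The measure of a box}
For $\delta>0$ and $T\ge0$ let
\[
\Bx_T(q)\df\left\{(h,v)\cdot q:\ |a-1|,|b|,\|x\|\le\delta,\ \ |c|\le\delta e^{-2T},\ \ \|y\|\le\delta e^{-T}\right\}.
\]

\begin{lem}\label{lem: box}
For every $\rho>0$ there are $\delta,C>0$ such that
\[
\mu(\Bx_T(q))\le Ce^{-(2+k)T}\qquad\text{for all } T\ge0 \text{ and } q\in g_T\K_\rho .
\]
\end{lem}

\begin{proof}
Let $p=g_{-T}q\in\K_\rho$. By \eqref{eq: equivariance}, $g_{-T}\Bx_T(q)=E\cdot p$, where
\[
E=\left\{(h,v):\ |a-1|,|c|,\|y\|\le\delta,\ \ |b|\le\delta e^{-2T},\ \ \|x\|\le\delta e^{-T}\right\}.
\]
Take $\delta$ so small that $d\ge\frac12$ on $E$, and that all the elements below lie in a neighborhood $\mathcal O$ which is valid for $\K_\rho$. Left multiplication by $(u_s,w)$, with $w\in W$, does not change $c,d,y$. It replaces $b$ by $b+sd$ and $x$ by $x+sy+w$. Let $s$ range over a maximal $5\delta e^{-2T}$-separated subset of $[-\delta,\delta]$, and $w$ over a maximal $3\delta e^{-T}$-separated subset of the $\delta$-ball in $W$. The sets $(u_s,w)E$ are then pairwise disjoint: the entry $b$ determines $s$, and then $x$ determines $w$. Their images in $\Y$ are therefore disjoint. They all have the same measure for $(g_{-T})_*\mu$, which is invariant under $U\times W$. Their number is at least a constant times $e^{(2+k)T}$.
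\end{proof}

\subsection{The drift argument}

\begin{prop}\label{prop: drift}
There are Borel sets $\Omega$, of measure arbitrarily close to one, with the following property. Let $q_n,q_n'\in\Omega$ be pairs whose displacements tend to the identity, with $\kappa_n>0$. Assume one of the following:
\begin{itemize}
\item[(a)] $\|y_n\|=O(\kappa_n)$;
\item[(b)] there are $T_n\to\infty$ such that the points $g_{-T_n}q_n$ lie in a compact set,
\[
\kappa_n^{-1}=O(e^{2T_n})\quad\text{ and }\quad \kappa_n+\|y_n\|=o(e^{-T_n}).
\]
\end{itemize}
Then every limit point of $\kappa_n^{-1}(c_n,y_n^\perp)$ belongs to $\mathfrak s$.
\end{prop}

\begin{proof}
Let $K\subset\Y_\infty$ be a compact set of generic points for $\mu$. Let $K_1$ be the set of $p\in K$ such that, in every ball of $W$ centered at $0$, the proportion of $w$ with $\Rel_w(p)\notin K$ is at most $4^{-k-1}$. Let $\Omega$ be the set of $q\in K$ such that
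\[
|\{s\in[0,\Theta]:u_sq\notin K_1\}|\le\Theta/100\qquad\text{for all }\Theta>0 .
\]
By the maximal ergodic inequalities for the actions of $W$ and of $U$, we have $1-\mu(\Omega)=O(1-\mu(K))$. So $\mu(\Omega)$ can be made as close to one as we wish.

Pass to a subsequence along which $\kappa_n^{-1}(c_n,y_n^\perp)\to(c_*,y_*)$. Fix a small $\varepsilon>0$ and take $n$ large. We suppress the index $n$. Implied constants may depend on the sequence, but not on $n$ or $\varepsilon$.

\textbf{Step 1. The choice of a time.} Let $\Theta\df\varepsilon/\kappa$, which tends to infinity with $n$. For $s\in[0,\Theta]$ we have $u_sh=\bar h\,u_t$, where
\[
\lambda=a+sc\in[\tfrac34,\tfrac43],\qquad \bar h=\begin{pmatrix}\lambda&0\\c&\lambda^{-1}\end{pmatrix},\qquad t=t(s)=\frac{b+sd}{\lambda}.
\]
By continuity in $s$ this identity also holds in $\widetilde G$. We have $t'(s)=\lambda^{-2}\ge\frac12$, and $t$ maps $[\Theta/2,\Theta]$ into $[0,2\Theta]$. Since $q,q'\in\Omega$, the set of $s\in[\Theta/2,\Theta]$ for which one of the points
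\[
p\df u_tq,\qquad p'\df u_sq'
\]
is outside $K_1$ has measure at most $5\Theta/100$. Fix $s\in[\Theta/2,\Theta]$ with $p,p'\in K_1$. By \eqref{eq: equivariance},
\[
p'=\Rel_{u_sv}(\bar hp),\qquad u_sv=x+sy+\bi y .
\]

\textbf{Step 2. Cancelling the drift along $W$.} Let $R\df\Theta\|y^W\|$. For $w$ in the ball of radius $R$ in $W$, the vector $w'\df\lambda w-sy^W$ lies in the ball of radius $3R$. The proportion of $w$ for which one of the points
\[
r\df\Rel_w(p),\qquad r'\df\Rel_{w'}(p')
\]
is outside $K$ is at most $4^{-k-1}(1+(3/\lambda)^k)<1$. Fix $w$ with $r,r'\in K$; if $R=0$ take $w=0$. Since $\bar hw=\lambda w+\bi cw$, we have
\begin{equation}\label{eq: two sums}
u_sv+w'=\bar hw+v'',\qquad\text{where }\ v''\df x+sy^\perp+\bi(y-cw).
\end{equation}

\textbf{Step 3. The group law.} We claim that
\begin{equation}\label{eq: claim}
r'=\Rel_{v''}(\bar hr).
\end{equation}
The left side is $\Rel_{w'}\Rel_{u_sv}(\bar hp)$ and the right side is $\Rel_{v''}\Rel_{\bar hw}(\bar hp)$. By \eqref{eq: two sums}, it is enough to verify the hypothesis of Lemma \ref{lem: law}(b) at the point $\bar hp$ for both compositions.

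Note that $|c|\Theta\le\varepsilon$, and hence $\|cw\|\le\varepsilon\|y\|$. It follows that each of the four vectors $u_sv$, $w'$, $\bar hw$, $v''$ has
\begin{equation}\label{eq: sizes}
\text{real part }\ O(\varepsilon+\Theta\|y\|)\qquad\text{and imaginary part }\ O(\kappa+\|y\|).
\end{equation}
Their images under $\bar h^{-1}$ also satisfy \eqref{eq: sizes}, because $|c|(\varepsilon+\Theta\|y\|)\le\kappa+\|y\|$.

In case (a) we apply $\bar h^{-1}$. The base point becomes $p\in K$, and the four vectors have norm $O(\varepsilon)$. This suffices when $\varepsilon$ is small compared to $\min_K\sys$.

In case (b) we apply $g_{-T}\bar h^{-1}$. Here $\Theta=O(e^{2T})$, so the base point
\[
g_{-T}p=u_{te^{-2T}}\,g_{-T}q
\]
stays in a compact set. The four vectors now have real part $O(e^{-T}+e^T\|y\|)$ and imaginary part $O(e^T(\kappa+\|y\|))$. Both tend to zero. This proves \eqref{eq: claim}.

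\textbf{Step 4. Passing to the limit.} Along a subsequence, $r\to r_*\in K$, $r'\to r_*'\in K$ and $s\kappa\to\sigma\in[\varepsilon/2,\varepsilon]$. Then $v''\to\sigma y_*$ and $\bar h\to g_\tau$, where $e^\tau=1+\sigma c_*$. By \eqref{eq: claim} and continuity, $r_*'=\Rel_{\sigma y_*}(g_\tau r_*)$. Both $r_*$ and $r_*'$ are generic for $\mu$, so $(g_\tau,\sigma y_*)$ stabilizes $\mu$ by Remark \ref{rem: generic}. The stabilizer is a closed subgroup, so letting $\varepsilon\to0$ gives $(c_*,y_*)\in\mathfrak s$.
\end{proof}

We now show that pairs to which Proposition \ref{prop: drift} applies always exist.

\begin{prop}\label{prop: pairs}
We have $\mathfrak s\ne\{0\}$.
\end{prop}

\begin{proof}
Choose a plaque $P$, and $\Omega$ as in Proposition \ref{prop: drift}, with $\mu(P\cap\Omega)>0$. Apply Corollary \ref{cor: nondiv}(II) to the measures $(g_{-T})_*\mu$. It gives $\rho$ such that for all $T$, the set $E_T\df P\cap\Omega\cap g_T\K_\rho$ has measure at least $\frac12\mu(P\cap\Omega)$. Let $\delta$ be as in Lemma \ref{lem: box}.

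Let $T$ be a large integer. Partition $P$ into cells of diameter at most $1/T$, on each of which $\zeta^W$ varies by at most $e^{-T}/T$. This can be done with $O(T^De^{kT})$ cells, where $D=k+\dim L$. So some cell meets $E_T$ in a set of measure at least a constant times $T^{-D}e^{-kT}$. This is much larger than $e^{-(2+k)T}$. By Lemma \ref{lem: box}, the cell contains points $q,q'\in E_T$ with $q'\notin\Bx_T(q)$.

The displacement of this pair is $O(1/T)$. Hence $|c|>\delta e^{-2T}$ or $\|y\|>\delta e^{-T}$. By \eqref{eq: displacement},
\begin{equation}\label{eq: y small}
\|y\|=O(\kappa+e^{-T}/T).
\end{equation}
In either case, therefore, $\kappa\ge\delta e^{-2T}$ for large $T$. If $\kappa\ge e^{-T}/T$ for infinitely many $T$, then by \eqref{eq: y small} these pairs satisfy (a). Otherwise they satisfy (b). So $\mathfrak s$ contains a limit point of $\kappa^{-1}(c,y^\perp)$, and such a limit point is nonzero.
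\end{proof}

\subsection{Identification of the measure}
By \eqref{eq: maximal} and Proposition \ref{prop: pairs}, a real Rel push of $\mu$ is $B$-invariant. For connected surfaces one could now quote \cite{EM}. We need disconnected surfaces as well, so we give a direct argument. It takes the place of the usual entropy argument.

\begin{thm}\label{thm: leaf}
Let $\mu$ be an ergodic saddle connection free $U$-invariant measure on $\Y$ which is carried by a leaf of $\F$. Then $\mu=\Rel_{z*}m_\N$ for some rank-one locus $\N$ in this leaf and some $z\in Z_\N^\perp$.
\end{thm}

\begin{proof}
We have $\mathfrak s=\R\,(1,-z)$ for some $z\in W^\perp$. The corresponding one-parameter group is $\Rel_z\circ g_t\circ\Rel_{-z}$. Replacing $\mu$ by $(\Rel_{-z})_*\mu$ does not change $W$ or the leaf. So we may assume that $\mu$ is $B$-invariant and $\mathfrak s=\R\times\{0\}$. We will show that $\mu=m_\N$ with $Z_\N=W$.

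By the Mautner phenomenon, an $A$-invariant function in $L^2(\mu)$ is $U$-invariant. Thus $\mu$ is ergodic for $A$, and the set
\[
\mathcal G\df\left\{q\in\Y:\ \frac1T\int_0^T\delta_{g_{-t}q}\,dt\longrightarrow\mu\right\}
\]
has full measure. For $\varphi\in C_c(\Y)$, Lemma \ref{lem: law}(a) shows that $\varphi(\Rel_v(hq))-\varphi(q)\to0$ as $(h,v)\to\Id$, uniformly over all $q$ for which it is defined. Since $g_{-t}$ contracts $U\times Z$, the set $\mathcal G$ is preserved by the local action of $B\ltimes Z$.

\textbf{Step 1. A Lipschitz condition.} Choose $\Omega$ as in Proposition \ref{prop: drift} and a plaque $P=\mathcal O\cdot q_0$ with $\mu(P\cap\Omega)>0$. All sufficiently close pairs in $P\cap\Omega$ satisfy
\begin{equation}\label{eq: lipschitz}
\|y^\perp\|\le|c|+\|y^W\| .
\end{equation}
Indeed, a sequence of closer and closer pairs violating \eqref{eq: lipschitz} has $\kappa=\|y^\perp\|$ and satisfies (a). It would give $(c_*,y_*)\in\mathfrak s$ with $y_*\ne0$. Fix a compact set $K\subset P\cap\Omega\cap\mathcal G$ of positive measure, so small that \eqref{eq: lipschitz} holds for all pairs in $K$.

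\textbf{Step 2. A projection of positive volume.} Let $\psi\df(\gamma,\zeta^W):K\to\R\times W$. We show that $\psi(K)$ has positive Lebesgue measure. Choose $\rho$ with $\mu(K\cap g_T\K_\rho)\ge\frac12\mu(K)$ for all $T$, and let $\delta$ be as in Lemma \ref{lem: box}. Cut $K$ into finitely many pieces, in each of which all displacements satisfy $|a-1|,|b|,\|x\|\le\delta$. Tile $\R\times W$ by boxes with side $\delta'e^{-2T}$ along $\R$ and sides $\delta'e^{-T}$ along $W$.

Suppose $q,q'$ lie in the same piece and $\psi(q),\psi(q')$ lie in the same tile. By \eqref{eq: displacement} and \eqref{eq: lipschitz}, $|c|=O(\delta'e^{-2T})$ and $\|y\|=O(\delta'e^{-T})$. So $q'\in\Bx_T(q)$, provided $\delta'$ is small enough, independently of $T$. By Lemma \ref{lem: box}, the preimage of each tile meets $K\cap g_T\K_\rho$ in a set of measure $O(e^{-(2+k)T})$. The tiles that meet $\psi(K)$ therefore have total volume bounded below independently of $T$. Since $\psi(K)$ is compact, it has positive measure.

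\textbf{Step 3. Invariance under $\widetilde G$.} By Fubini's theorem there is $\zeta_0\in W$ such that the compact set $J\df\{\gamma:(\gamma,\zeta_0)\in\psi(K)\}$ has positive length. By \eqref{eq: displacement} and \eqref{eq: lipschitz}, on $\psi^{-1}(J\times\{\zeta_0\})$ we have $\zeta=f(\gamma)$ for a Lipschitz function $f:J\to Z$. By \eqref{eq: decomposition},
\[
p(\gamma)\df(u^-_\gamma,\bi f(\gamma))\cdot q_0\in\mathcal G\qquad\text{for all }\gamma\in J .
\]
Fix $r\in\R$ and $\varphi\in C_c(\Y)$, and let $t$ be large. If $\gamma$ and $\gamma'=\gamma+e^{-2t}r$ both lie in $J$, then
\[
g_{-t}\,p(\gamma')=\Rel_{\bi e^t(f(\gamma')-f(\gamma))}\big(u^-_r\,g_{-t}\,p(\gamma)\big),
\]
and the Rel vector here has norm $O(e^{-t})$. Also, $|J\,\triangle\,(J-e^{-2t}r)|\to0$. Hence
\[
\int_J\varphi(u_r^-g_{-t}p(\gamma))\,d\gamma-\int_J\varphi(g_{-t}p(\gamma))\,d\gamma\ \underset{t\to\infty}{\longrightarrow}\ 0 .
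\]
Averaging over $t\in[0,T]$ and using $p(\gamma)\in\mathcal G$ gives $\int\varphi\circ u_r^-\,d\mu=\int\varphi\,d\mu$. So $\mu$ is invariant under $B$ and all $u_r^-$, and hence under $\widetilde G$.

\textbf{Step 4. A single leaf of $\F_W$.} As a distribution, $\mu$ is annihilated by the vector fields of $\widetilde G$ and of $W$. Rotating by $\pi/2$, we see that it is also annihilated by those of $\bi W$. So in a foliated chart for $\F_W$, it is the product of Haar measure and a transverse measure.

After shrinking $K$ and $P$ and changing $q_0$, we may assume that $P$ consists of the points $(M,w+M\theta)\cdot q_0$, with $(M,w)$ near the identity in $L_W$ and $\theta$ near $0$ in $(W^\perp)_\C$. Then $\mu|_P=dM\,dw\,d\tau(\theta)$ for some finite measure $\tau$. By Fubini's theorem, there is a set of $(M,w,\theta,\theta')$ of positive measure for which both points $(M,w+M\theta)\cdot q_0$ and $(M,w+M\theta')\cdot q_0$ lie in $K$. The displacement of such a pair is $(\Id,M(\theta'-\theta))$, so it has $c=0$ and $y^W=0$. By \eqref{eq: lipschitz}, the imaginary part of $M(\theta'-\theta)$ vanishes. For fixed $\theta\ne\theta'$ this happens only for a null set of $M$. Hence the diagonal has positive measure for $\tau\times\tau$, which means that $\tau$ has an atom.

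Thus some leaf $\N$ of $\F_W$ has positive measure, and by ergodicity it has full measure. On the connected manifold $\N$, the measure $\mu$ is locally a constant multiple of the volume. So $\N$ has finite volume and $\mu=m_\N$.
\end{proof}

\section{Time spent near singular sets}\label{sec: passage}
The {\em singular set} of a rank-one locus $\N$ is
\[
\Sing(\N)\df\{\Rel_x(n):n\in\N_\infty,\ x\in Z\}=\{\Rel_x(n):n\in\N_\infty,\ x\in Z_\N^\perp\}.
\]
The next two statements are versions of \cite[Props.~5.3 and 5.7]{CWY} for our setting.

\begin{lem}\label{lem: injective}
The map $\N_\infty\times Z_\N^\perp\to\Y_\infty$, $(n,x)\mapsto\Rel_x(n)$, is injective.
\end{lem}

\begin{proof}
Otherwise there are $n\in\N_\infty$ and $0\ne x\in Z_\N^\perp$ with $\Rel_x(n)\in\N$. By Corollary \ref{cor: nondiv}(I), for each $t$ there is $s$ such that $n_t=g_{-t}u_sn$ lies in a fixed compact subset of $\N$. Then $\Rel_{e^{-t}x}(n_t)\in\N$. This is impossible for large $t$, because $\N$ is a closed embedded submanifold and the vector field $x$ is nowhere tangent to it.
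\end{proof}

\begin{prop}\label{prop: passage}
Let $X\subset\Y_\infty$ be of rank one, let $\N$ be a rank-one locus, and let $p\in X\sm\Sing(\N)$. Then every weak-$*$ limit $\nu$ of the orbit averages of $p$ satisfies $\nu(X)=1$ and $\nu(\Sing(\N))=0$.
\end{prop}

\begin{proof}
The first assertion holds by Corollary \ref{cor: nondiv}, since $X$ is closed in $\Y_\infty$. In the rest of the proof, $x$ and $y$ denote elements of $Z_\N^\perp$. By Lemma \ref{lem: injective} and inner regularity, it is enough to show that $\nu(K)=0$ for the compact sets
\[
K=X\cap\{\Rel_x(n):n\in K_0,\ \|x\|\le r\},
\]
where $K_0\subset\N_\infty$ is compact and $r>0$. Let $0<\varepsilon<1$, and let $\rho$ be as in Corollary \ref{cor: nondiv}. Put $R\df(2r+2)/\varepsilon$ and $R'\df R+r+1$, and choose $\tau$ with $e^{-\tau}R'<\rho/2$.

\textbf{Step 1. A neighborhood of $K$.} For small $\delta>0$, the set
\[
F\df\{\Rel_{x+\bi y}(n):\ n\in\N\cap g_\tau\K_\rho,\ \ r+1\le\|x\|\le R',\ \ \|y\|\le\delta\}
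\]
is well defined and compact, by Lemma \ref{lem: law}(a) and \eqref{eq: equivariance}. For $\delta=0$ it is disjoint from $K$ by Lemma \ref{lem: injective}, so this remains true for small $\delta$. Apply Corollary \ref{cor: nondiv}(I) to $g_{-\tau}K_0$. We obtain a neighborhood $\mathcal W$ of $K_0$ in $\N$ such that, after decreasing $\delta$,
\begin{equation}\label{eq: returns}
|\{t\in[-\Theta,\Theta]:u_tn\notin g_\tau\K_\rho\}|\le2\varepsilon\Theta\qquad\text{for }n\in\mathcal W,\ \ \Theta\ge R/\delta .
\end{equation}
In period coordinates, the map $(n,x,y)\mapsto\Rel_{x+\bi y}(n)$ is a local diffeomorphism into a leaf of $\F$. Since $X$ is of rank one, there is an open set $\mathcal U\supset K$, disjoint from $F$, such that each point of $\mathcal U\cap X$ can be written as
\begin{equation}\label{eq: form}
\Rel_{x+\bi y}(n),\qquad n\in\mathcal W,\quad\|x\|<r+1,\quad\|y\|<\delta .
\end{equation}

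\textbf{Step 2. One visit.} Suppose that $s\ge0$ and $u_sp\in\mathcal U$, and write $u_sp$ as in \eqref{eq: form}. Since $p\notin\Sing(\N)$, we have $y\neq0$. Let $\Theta_s\df R/\|y\|$ and $I_s\df(s-\Theta_s,s+\Theta_s)$. We have
\begin{equation}\label{eq: shear}
u_{s+t}p=\Rel_{x+ty+\bi y}(u_tn).
\end{equation}
If $\varepsilon\Theta_s\le|t|\le\Theta_s$ then $r+1\le\|x+ty\|\le R'$. If moreover $u_tn\in g_\tau\K_\rho$, then $u_{s+t}p$ lies in $F$ and so not in $\mathcal U$. By \eqref{eq: returns},
\begin{equation}\label{eq: one visit}
|\{t\in I_s:u_tp\in\mathcal U\}|\le2\varepsilon|I_s| .
\end{equation}

\textbf{Step 3. Covering.} The compact set $\{\Rel_{x'}(p):x'\in Z,\ \|x'\|\le R'\}$ is disjoint from the closed set $\N$. So there is $\delta_0>0$ such that $\Rel_{x'+\bi y'}(p)\notin\N$ when $\|x'\|\le R'$ and $\|y'\|<\delta_0$. If $\Theta_s\ge s$, then \eqref{eq: shear} with $t=-s$ shows that $\|y\|\ge\delta_0$, that is, $\Theta_s\le R/\delta_0$. Hence for $T\ge R/\delta_0$, all the intervals $I_s$ with $s\in[0,T]$ lie in $[-T,2T]$. Any compact subset of $\{s\in[0,T]:u_sp\in\mathcal U\}$ is covered by finitely many of them, with multiplicity at most two. By \eqref{eq: one visit}, its measure is at most $12\varepsilon T$. So $\nu(K)\le\nu(\mathcal U)\le12\varepsilon$, and $\varepsilon$ was arbitrary.
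\end{proof}

\section{Equidistribution of orbits without horizontal saddle connections}

\begin{thm}\label{thm: generic}
Let $X\subset\Y_\infty$ be of rank one and let $p\in X$. There are a rank-one locus $\N$ and $x\in Z$ such that $p\in\Rel_x(\N_\infty)$ and $p$ is generic for $\Rel_{x*}m_\N$. The measure $m_\N$ of every rank-one locus is ergodic for $U$.
\end{thm}

\begin{proof}
\textbf{Step 1.} Let $\nu$ be a limit of the orbit averages of $p$. Almost every ergodic component of $\nu$ is carried by $X$, and hence by one of the countably many leaves of $\F$ that meet $X$. By Theorem \ref{thm: leaf} it is of the form $\Rel_{z*}m_{\N'}$ with $z\in Z_{\N'}^\perp$, so it is carried by $\Sing(\N')$. By Lemma \ref{lem: countable}, only countably many loci $\N'$ can occur. By Proposition \ref{prop: passage}, for almost every component we therefore have $p\in\Sing(\N')$. In particular, $p$ lies in some singular set.

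\textbf{Step 2.} Suppose that $\Rel_{z*}m_{\N'}$ is supported in a rank-one locus $\N$. Applying $g_{-t}$ shows that $\Rel_{e^{-t}z}(\N'_\infty)\subset\N$ for all $t$. Letting $t\to\infty$, we get
\begin{equation}\label{eq: inclusion}
\N'\subset\N,\qquad Z_{\N'}\subset Z_\N,\qquad z\in Z_\N .
\end{equation}
If in addition $\dim\N'\ge\dim\N$, then $\N'=\N$ and $\Rel_{z*}m_{\N'}=m_\N$.

\textbf{Step 3.} Choose $\N$ of least dimension with $p\in\Sing(\N)$, and write $p=\Rel_x(p')$ with $p'\in\N_\infty$. Apply Step 1 to $p'$ and the set $\N_\infty$. For any limit of the orbit averages of $p'$, almost every ergodic component is a measure $\Rel_{z*}m_{\N'}$ supported in $\N$, with $p'\in\Sing(\N')$. Then $p\in\Sing(\N')$, so $\dim\N'\ge\dim\N$. By Step 2 the component equals $m_\N$. Thus $p'$ is generic for $m_\N$, and $p$ is generic for $\Rel_{x*}m_\N$ by Remark \ref{rem: generic}.

\textbf{Step 4.} Let $\N$ be any rank-one locus. By Theorem \ref{thm: leaf}, the ergodic components of $m_\N$ are measures $\Rel_{z*}m_{\N'}$, with $z\in Z_{\N'}^\perp$, which satisfy \eqref{eq: inclusion}. If $\N'\ne\N$, such a measure is carried by the image of $\N'_\infty\times(Z_\N\cap Z_{\N'}^\perp)$ under Rel. This set has dimension at most $3+\dim Z_{\N'}+\dim Z_\N<\dim\N$, so it is $m_\N$-null. There are countably many $\N'$, so almost every component equals $m_\N$.
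\end{proof}

\begin{thm}[Weak classification]\label{thm: weak}
Let $\M\subset\H$ be a rank-one invariant subvariety, and let $\mu$ be an ergodic saddle connection free $U$-invariant measure on $\M$. Then $\mu=\Rel_{x*}m_{\M'}$ for some invariant subvariety $\M'\subset\M$ and some $x\in Z_\M$.
\end{thm}

\begin{proof}
Let $\pi:\Y\to\H$ be the finite cover by framed surfaces. Take $q\in\M_\infty$ generic for $\mu$, and apply Theorem \ref{thm: generic} to a lift of $q$ and to $X=\pi^{-1}(\M_\infty)$. It gives $\mu=\Rel_{x*}\pi_*m_\N$ with $x\in Z$. The measure $\pi_*m_\N$ is $G$-invariant and ergodic, so it equals $m_{\M'}$ for an invariant subvariety $\M'$. Applying $g_{-t}$ shows that $\Rel_{e^{-t}x}(\M'_\infty)\subset\M$ for all $t$. Letting $t\to\infty$ gives $\M'\subset\M$, and, by local finiteness, $x\in Z_\M$.
\end{proof}

\section{Adding horizontal saddle connections}

\subsection{Opening maps}
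We describe a surgery that replaces the singularities of a surface by a graph of horizontal segments. Splitting a zero and the slit construction are special cases.

Let $I=[-R,R]\subset\C$. Let $f:D\to\C$ be a finite branched cover, possibly disconnected. Let $\Sigma\subset f^{-1}((-R,R))$ be a finite labeled set which contains the critical points of $f$ and meets each component of $D$. The set $\Gamma\df f^{-1}(I)$ is a finite graph. Over the annulus $\C\sm I$ the map $f$ is an unbranched cover. Hence over $\C\sm I$ it is isomorphic to a cover of the form
\[
f_0:D_0=\bigsqcup_j\C\longrightarrow\C,\qquad f_0(z)=z^{m_j}\text{ on the $j$-th copy of }\C .
\]
The set $\Gamma_0\df f_0^{-1}(I)$ is a disjoint union of stars. Fix an isomorphism of covers $\iota:D\sm\Gamma\to D_0\sm\Gamma_0$. We give $D$ and $D_0$ the translation structures pulled back from $\C$.

Let $\Y$ be a space of framed surfaces whose singularities have cone angles $2\pi m_j$, and let $p\in\Y_\infty$. The horizontal separatrices of $p$ are infinite and disjoint, so their initial segments of length $R$ form a copy of $\Gamma_0$. If $Q$ is a thin convex neighborhood of $I$, this extends to a translation embedding $f_0^{-1}(Q)\to p$. The embedding is unique if we require it to take the positive real axes to the framing. Remove $\Gamma_0$ from $p$, and glue in $f^{-1}(Q)$ by means of $\iota$. The result is a closed translation surface $\Phi(p)$ of area one with singular set $\Sigma$, and it does not depend on $Q$. Whether it is connected does not depend on $p$.

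\begin{defin}
When the surfaces $\Phi(p)$ are connected, they lie in a single stratum $\H$, and we call $\Phi:\Y_\infty\to\H$ an {\em opening map}.
\end{defin}

\begin{lem}\label{lem: opening}
An opening map is continuous and $U$-equivariant. If $\M\subset\H$ is a rank-one invariant subvariety, then $\Phi^{-1}(\M)$ is of rank one in the sense of Definition \ref{def: rank one set}.
\end{lem}

\begin{proof}
Let $p_n\to p$. The same $Q$ can be used for $p$ and for all $p_n$ with $n$ large. There are piecewise affine comparison maps $p\to p_n$, with derivatives tending to the identity, which are the identity on $f_0^{-1}(Q)$. They induce comparison maps $\Phi(p)\to\Phi(p_n)$ with the same property, so $\Phi(p_n)\to\Phi(p)$.

The isotopy $(u_s)$ of $\C$ fixes the real axis pointwise, and the real axis contains all critical values. So the isotopy lifts uniquely to isotopies of $D$ and $D_0$, which fix $\Gamma$ and $\Gamma_0$ and commute with $\iota$. Thus $u_s$ carries the surgery on $p$ using $Q$ to the surgery on $u_sp$ using $u_sQ$. This proves equivariance.

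It follows that $\Phi^{-1}(\M)$ is $U$-invariant and closed in $\Y_\infty$. Suppose that $p_n\to p$ in this set. The stars of $\Gamma_0$ have disjoint disk neighborhoods, so the absolute homology of $p$ is spanned by closed curves that avoid $\Gamma_0$. These are also closed curves on $\Phi(p)$, with the same holonomy, and the same is true of their images in $p_n$ and $\Phi(p_n)$. Apply \eqref{eq: rank one} to $\Phi(p_n)\to\Phi(p)$. It gives $h_n\to\Id$ in $G$ such that $v_n=\dev(p_n)-h_n\dev(p)$ lies in $Z_\C$. Then $v_n\to0$ and $p_n=(h_n,v_n)\cdot p$.
\end{proof}

\begin{remark}\label{rem: affine}
Let $(S_0,\Sigma_0)$ be the surface underlying $p$. There is a surjection
\[
H_1(S,\Sigma)\to H_1(S,\Gamma)\cong H_1(S_0,\Gamma_0)\cong H_1(S_0,\Sigma_0),\qquad\sigma\mapsto\bar\sigma .
\]
Since $f$ and $f_0$ are primitives of the one-forms near $\Gamma$ and $\Gamma_0$, we have $\dev(\Phi(p))(\sigma)=\dev(p)(\bar\sigma)+f(\partial\sigma)$. So in period coordinates, $\Phi$ is locally the restriction of an injective affine map.
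\end{remark}

\subsection{A dichotomy}
A surface is {\em horizontally periodic} if its horizontal cylinders have total area one. We use the theorem of Smillie and Weiss \cite{SW} that every $U$-orbit closure in a stratum contains such a surface. The first step of the next proof is close to an argument of Wright \cite{Wr}.

\begin{prop}\label{prop: dichotomy}
Let $\M$ be a rank-one invariant subvariety and let $q\in\M$. Either $q$ is horizontally periodic, or $q=\Phi(p)$ for some opening map $\Phi:\Y_\infty\to\H$ and some $p\in\Y_\infty$.
\end{prop}

\begin{proof}
Let $\Xi$ be the finite graph in $q$ whose vertices are the singularities and whose edges are the horizontal saddle connections.

\textbf{Step 1.} Suppose that some closed path in $\Xi$ has holonomy $(\lambda,0)$ with $\lambda\ne0$. Choose $q_n=u_{s_n}q$ converging to a horizontally periodic surface $q_*$, and choose markings so that the convergence holds in $\H_{\mathrm m}$. The closed path has the same length on all the $q_n$, so it represents only finitely many homology classes. After passing to a subsequence, it represents a single class. This class has holonomy $(\lambda,0)$ on every $q_n$, and hence on $q_*$. Therefore the matrices $h_n$ in \eqref{eq: rank one} fix $(\lambda,0)$.

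It follows that the core curves of the horizontal cylinders of $q_*$ have horizontal holonomy on $q_n$. These cylinders persist on $q_n$ for large $n$, with almost the same areas, and they are horizontal. So the total area of the horizontal cylinders of $q_n$ tends to one. This area is the same for $q_n$ as for $q$. Hence $q$ is horizontally periodic.

\textbf{Step 2.} Suppose that all closed paths in $\Xi$ have zero holonomy. Then the one-form of $q$ has a real primitive $f$ on $\Xi$. Choose $R>\max|f|$. The horizontal separatrices which are not saddle connections are infinite and disjoint. Continue $f$ along each of them until it reaches $\pm R$. This gives a finite embedded graph $\Gamma\supset\Xi$, and $f$ extends to a holomorphic primitive on a neighborhood of $\Gamma$.

At each point of $\Gamma$ with $|f|<R$, all the horizontal directions are contained in $\Gamma$. So $\Gamma$ has a compact neighborhood $\mathcal V$ with $\mathcal V\cap f^{-1}([-R,R])=\Gamma$. Let $Q$ be a convex neighborhood of $[-R,R]$ which misses $f(\partial\mathcal V)$. Then $f:\mathcal V\cap f^{-1}(Q)\to Q$ is proper, so it is a finite branched cover. It extends to a branched cover $D\to\C$ with no further branch points.

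Now perform the surgery in reverse: remove $\Gamma$ from $q$ and glue in $f_0^{-1}(Q)$. We obtain a closed, possibly disconnected, framed surface $p$. Since $q$ is connected, each component of $p$ contains the center of a star of $\Gamma_0$. A horizontal separatrix of $p$ runs along $\Gamma_0$ for length $R$. After that it follows the part of an infinite separatrix of $q$ that lies outside $\Gamma$. So $p$ has no horizontal saddle connections, and $q=\Phi(p)$ by construction.
\end{proof}

\subsection{The complete classification}
Let $q$ be horizontally periodic, with $m$ horizontal cylinders. Twisting the cylinders independently defines a continuous map $\R^m/\mathbb Z^m\to\H$, which takes $0$ to $q$ and takes a linear flow to the horocycle flow \cite{SW}. The closure of the linear orbit of $0$ is a subtorus. We call the image of its Haar measure the {\em toral measure} of $q$.

\begin{thm}\label{thm: main}
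Let $\M\subset\H$ be a rank-one invariant subvariety. Every $q\in\M$ is generic for an ergodic $U$-invariant measure $\mu_q$, and $\supp\mu_q=\overline{Uq}$. Moreover, one of the following holds.
\begin{enumerate}
\item The surface $q$ is horizontally periodic, and $\mu_q$ is its toral measure.
\item There are an opening map $\Phi:\Y_\infty\to\H$, a rank-one locus $\N\subset\Y$ and a real Rel vector $x$ of $\Y$ such that
\[
\mu_q=(\Phi\circ\Rel_x)_*m_\N\qquad\text{and}\qquad\overline{Uq}=\overline{\Phi(\Rel_x(\N_\infty))}.
\]
\end{enumerate}
The ergodic $U$-invariant measures on $\M$ are exactly the measures of these two forms which are supported in $\M$.
\end{thm}

\begin{proof}
If $q$ is horizontally periodic, the assertions about $q$ follow from the Kronecker--Weyl theorem. Otherwise, write $q=\Phi(p)$ as in Proposition \ref{prop: dichotomy}. By Lemma \ref{lem: opening}, the set $X=\Phi^{-1}(\M)$ is of rank one. By Theorem \ref{thm: generic}, there are $\N$ and $x$ such that $p\in\Rel_x(\N_\infty)$ and $p$ is generic for $\Rel_{x*}m_\N$. By Remark \ref{rem: generic}, $q$ is generic for $\mu_q=(\Phi\circ\Rel_x)_*m_\N$.

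The map $\Phi\circ\Rel_x$ is continuous on $\N_\infty$, and $m_\N$ has full support in $\N$. So the support of $\mu_q$ is the closure of $\Phi(\Rel_x(\N_\infty))$. This closed $U$-invariant set contains $q$, and so it contains $\overline{Uq}$. The reverse inclusion holds because $q$ is generic for $\mu_q$.

Every measure of one of the two forms is the image of an ergodic measure under an equivariant map, so it is ergodic. Conversely, an ergodic measure on $\M$ has a generic point $q\in\M$, and then it equals $\mu_q$.
\end{proof}

By Remark \ref{rem: affine}, the measures in (2) are images of $m_\N$ under maps which are locally injective and affine in period coordinates. So they are affine measures, like the toral ones.

\section{Large circles, counting, and rank two}
The three conclusions below are proved in \cite[Thms.~7.3--7.5]{CWY} for any rank-one invariant subvariety that satisfies the weak classification. By Theorem \ref{thm: weak}, this hypothesis always holds.

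\begin{cor}\label{cor: counting}
Let $\M$ be a rank-one invariant subvariety and let $q\in\M$. Let $r_\theta$ be the rotation by angle $\theta$.
\begin{enumerate}
\item For each ergodic $U$-invariant measure $\mu$ on $\M$, the measures $g_{t*}\mu$ converge as $t\to\infty$ to the affine measure of an invariant subvariety.
\item The measures $\frac1{2\pi}\int_0^{2\pi}\delta_{g_tr_\theta q}\,d\theta$ converge as $t\to\infty$ to $m_{\overline{Gq}}$.
\item The number of saddle connections on $q$ of length at most $R$ is asymptotic to $c_qR^2$ as $R\to\infty$, for some $c_q>0$.
\end{enumerate}
\end{cor}

Finally we show that Theorem \ref{thm: weak} does not extend to rank two. The construction is that of Calta, with the real Rel vector replaced by another class that has finite monodromy.

\begin{prop}\label{prop: rank two}
There is a rank-two invariant subvariety of $\H(1,1,1,1)$ which does not satisfy the weak classification of $U$-invariant measures.
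\end{prop}

\begin{proof}
Let $q_0$ be the curve $w^4=z^4+1$ with the form $dz/w^2$, scaled to area one. It lies on the closed $G$-orbit of the Eierlegende Wollmilchsau \cite{HS,FM}. Consider the involutions $\iota(z,w)=(z,-w)$ and $\tau(z,w)=(-z,w)$. The holomorphic forms $dz/w^2$, $dz/w^3$, $z\,dz/w^3$ are eigenvectors, with signs $(+,-,-)$ for $\iota$ and $(-,-,+)$ for $\tau$. The deformations of $q_0$ that retain an involution $\tau$ negating the form make up an invariant subvariety $\M$, a Prym locus. It is modeled on the $(-1)$-eigenspace $V$ of $\tau$ in $H^1(S,\Sigma;\R)$. We have $\dim\Res(V)=4$, so $\M$ has rank two.

Let $E$ be the $(-1)$-eigenspace of $\iota$ in $H^1(S,\Sigma;\R)$. Since $\iota$ fixes $\Sigma$ pointwise, $\Res$ maps $E$ isomorphically onto the symplectic complement of the plane spanned by the real and imaginary parts of $dz/w^2$. By a theorem of Matheus and Yoccoz \cite{MY}, the affine group of $q_0$ acts on $E$ through a finite group. By the list of signs, there is a nonzero $\beta\in E\cap V$. The affine maps which fix $\beta$ and fix $\Sigma$ pointwise form a subgroup of finite index, so their derivatives form a lattice $\Lambda\subset G$.

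Mark $q_0$, and let $\Psi_r(h)$ be the result of flowing from $hq_0$ for time $r$ along the constant real vector field $\beta$. This flow preserves the area and is tangent to $V_\C$. So $\Psi_r$ is a partially defined map $G/\Lambda\to\M$. It commutes with $U$, and $g_{-t}\Psi_1=\Psi_{e^{-t}}g_{-t}$. For almost every $h$, the trajectory $g_{-t}h$ returns to a compact set at arbitrarily large times. For such $h$, the surface $\Psi_1(h)$ is defined, and $g_{-t}\Psi_1(h)$ also returns to a compact set. Hence $\Psi_1(h)$ has no horizontal saddle connections. The image $\mu$ of Haar measure under $\Psi_1$ is therefore an ergodic saddle connection free $U$-invariant measure on $\M$.

Choose an integral absolute cycle $\sigma$ with $\iota_*\sigma=-\sigma$ and $\beta(\sigma)\neq0$. Its holonomy is zero on $hq_0$, so it is $(\beta(\sigma),0)$ on $\Psi_1(h)$. Thus $\mu$-almost every surface has a nonzero horizontal absolute period. For a rotation invariant measure such as $m_\N$, almost no surface has one, and Rel does not change absolute periods. So $\mu$ is not of the form $\Rel_{x*}m_\N$.
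\end{proof}

\end{document}
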